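\documentclass{amsart}
\usepackage[top=2.8cm,left=2.8cm,right=2.8cm,bottom=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zbar}{\overline{\mathbb{Z}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\bS}{\mathbb{S}}

\begin{document}

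\title{The integral motive of a very general $K3$ surface is not of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Kuga--Satake construction, the rational Hodge structure of a projective $K3$ surface is a direct summand of the cohomology of an abelian variety. We prove that this fails over the integers and we determine the exact defect. For a very general polarized $K3$ surface, and for a very general cubic fourfold, $m$ times the identity of the middle cohomology factors through the integral cohomology of abelian varieties if and only if $256$ divides $m$. As an application, a dominant rational map from a product of two curves to a very general $K3$ surface has degree divisible by $512$, and no $K3$ surface of Picard number one receives such a map of odd degree.
\end{abstract}

\maketitle

\section{Introduction}

A motive is of \textit{abelian type} if it lies in the pseudo-abelian rigid tensor category generated by the motives of curves and abelian varieties. The basic source of such motives, with rational coefficients, is a surface that is rationally dominated by a product of curves. Deligne \cite[\S 7]{deligne} and Schoen \cite{schoen} used Mumford--Tate groups to show that many varieties have cohomology which is not of abelian type, and therefore admit no such domination. For $K3$ surfaces the following is expected. It is recorded by Chen and Gounelas \cite[\S 3]{cg}, who attribute the question to Schoen.

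\begin{conj}\label{conj dpc}
A very general polarized complex $K3$ surface is not the target of a dominant rational map from a product of two curves.
\end{conj}

Some special $K3$ surfaces are dominated in this way, for instance Kummer surfaces and the surfaces of Picard number $16$ treated by Paranjape \cite{paranjape}. The method of Deligne and Schoen gives no obstruction for any $K3$ surface $S$. Indeed, Kuga and Satake \cite{ks} showed that $\HH^2(S,\Q)$ is a direct summand of $\HH^2(A,\Q)$ for an abelian variety $A$, and a proof that this embedding is algebraic has appeared in the preprint \cite{openai}.

In this article we settle the question of whether a very general $K3$ surface is also of abelian type with \emph{integral} coefficients. This cannot be decided by a computation in the Clifford algebra alone. One has to allow arbitrary abelian varieties, in which copies of the Kuga--Satake variety are glued to each other and to further factors along finite subgroups, and one has to allow cohomology of every degree. We treat all of these at once. Given morphisms $i:\HH^2(S,\Z)\to \HH^{2j+2}(A,\Z)(j)$ and $p$ in the opposite direction, we write the eigenvalue of $p\circ i$ on $\HH^{2,0}(S)$ as a sum of partial traces of $i\circ p$. Each partial trace is an algebraic integer, whatever the lattice $\HH^1(A,\Z)$ is. The partial traces are constant along the orbits of a $2$-subgroup of the Weyl group, and these orbits are large.

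All varieties are defined over $\C$. We prove the following.
\begin{enumerate}
\item Let $H$ be the middle integral cohomology of a very general polarized $K3$ surface or of a very general cubic fourfold. Then $m\cdot\id_H$ factors, up to Tate twists, through the integral cohomology of abelian varieties if and only if $256\mid m$. (Theorem \ref{thm exact})
\item The Chow motives of these varieties are not of abelian type, either with $\Z$-coefficients or with $\F_2$-coefficients. The integral birational motive of the $K3$ surface is not of abelian type either. (Corollaries \ref{cor chow} and \ref{cor birational})
\item A dominant rational map from a product of two curves to a very general polarized $K3$ surface has degree divisible by $512$. Similar statements hold for hyperk\"ahler varieties and Enriques surfaces. (Theorem \ref{thm degree} and Corollary \ref{cor table})
\item No $K3$ surface of Picard number one is dominated in odd degree by a product of two curves. (Theorem \ref{thm picard one})
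\end{enumerate}

Thus Conjecture \ref{conj dpc} holds for maps whose degree is not a multiple of $512$. We do not prove it for the remaining degrees. Remark \ref{rmk limit} explains why the present method stops there.

\section{Hodge structures of $K3$ type}

This section fixes notation and describes how the Hodge group of a Hodge structure of $K3$ type can act on the first cohomology of an abelian variety. The material is classical.

A \textit{Hodge lattice} is a free $\Z$-module of finite rank with a polarizable pure Hodge structure. Integral cohomology groups are always taken modulo torsion. A Hodge lattice \textit{of weight one} is understood to have types $(1,0)$ and $(0,1)$, so that it is $\HH^1(A,\Z)$ for an abelian variety $A$. A Hodge lattice $H$ is \textit{of $K3$ type} if it has types $(2,0)$, $(1,1)$, $(0,2)$ and $\dim H^{2,0}=1$. In that case
\[
H_\Q=T\oplus N,
\]
where $N$ has type $(1,1)$ and $T$ is the irreducible Hodge substructure with $H^{2,0}\subset T_\C$. Let $E$ be the endomorphism algebra of the Hodge structure $T$.

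\begin{thm}[Zarhin \cite{zarhin}; see also {\cite[Chapter 3, \S 3]{huybrechts}}]\label{thm zarhin}
The algebra $E$ is a totally real field or a CM field. Suppose that it is totally real, and write $T_\C=\bigoplus_\tau T_\tau$, where $\tau$ runs over the embeddings of $E$. Then a polarization restricts to a nondegenerate quadratic form on each $T_\tau$, and the complexified Lie algebra of the Hodge group of $H$ is $\bigoplus_\tau\so(T_\tau)$, acting trivially on $N_\C$.
\end{thm}

\begin{defn}
We say that $H$ has \textit{orthogonal rank} $n$ if $E$ is totally real and $\dim_ET=n$. We then put
\[
e(n)=\Big\lfloor\frac{n-3}{2}\Big\rfloor .
\]
\end{defn}

\begin{rmk}\label{rmk generic}
For a very general polarized $K3$ surface, polarized hyperk\"ahler variety with $b_2\geq 4$, or cubic fourfold, $T$ is the primitive cohomology and $E=\Q$. Indeed, the period map has open image in a quadric, and a very general point of this quadric lies neither in a rational hyperplane nor in an eigenspace of a nonscalar rational endomorphism. The orthogonal rank is therefore $21$ for the $K3$ surface and $b_2-1$ for the hyperk\"ahler variety. It is $22$ for the lattice $\HH^4(X,\Z)(1)$ of the cubic fourfold $X$. Note that $e(21)=e(22)=9$.
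\end{rmk}

Let $H$ have orthogonal rank $n$, with $n=3$ or $n\geq5$, so that $\so_n$ is simple. Let $V$ be any Hodge lattice of weight one, and let $\fm$ be the complexified Lie algebra of the Hodge group of $H\oplus V$. It is reductive and it surjects onto $\bigoplus_\tau\so(T_\tau)$. Hence for each $\tau$ there is a unique simple ideal $\fg_\tau\subset\fm$ that maps isomorphically onto $\so(T_\tau)$. A morphism of Hodge structures between Tate twists of tensor constructions on $H$ and $V$ commutes with $\fm$, and in particular with every $\fg_\tau$.

Let $\sigma$ be the embedding with $H^{2,0}\oplus H^{0,2}\subset T_\sigma$ and let $r=\lfloor n/2\rfloor$. Complete the isotropic lines $H^{2,0}$ and $H^{0,2}$ to a standard basis of the quadratic space $T_\sigma$. This determines a Cartan subalgebra of $\fg_\sigma$ whose nonzero weights on $T_\sigma$ are $\pm\epsilon_1,\ldots,\pm\epsilon_r$, and
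\begin{equation}\label{eq weight space}
\text{the $\epsilon_1$-weight space of $H_\C$ is $H^{2,0}$.}
\end{equation}
The Weyl group consists of the signed permutations of the $\epsilon_j$, with an even number of sign changes if $n$ is even. The weights $\frac12(\pm\epsilon_1\pm\cdots\pm\epsilon_r)$ are called the \textit{spin weights}. The next lemma is a case of the classification of Satake \cite{satake} and Deligne \cite[\S 1.3]{shimura}; we include the short proof.

\begin{lem}\label{lem spin}
Every nonzero weight of $\fg_\sigma$ on $V_\C$ is a spin weight.
\end{lem}

\begin{proof}
Let $\mu\in\fm$ be the element that acts on classes of type $(p,q)$ by $(p-q)/2$. Write $\fm=\fg_\sigma\oplus\fm'$ as a sum of ideals, and accordingly $\mu=\mu_1+\mu'$. Since $\fm'$ acts trivially on $T_\sigma$, the element $\mu_1$ lies in our Cartan subalgebra, with $\epsilon_1(\mu_1)=1$ and $\epsilon_j(\mu_1)=0$ for $j>1$.

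An irreducible $\fm$-summand of $V_\C$ has the form $U\otimes U'$, where $U$ is a representation of $\fg_\sigma$ and $U'$ is one of $\fm'$. The eigenvalues of $\mu$ on $V_\C$ are $\pm\frac12$, so any two eigenvalues of $\mu_1$ on $U$ differ by at most $1$. Let $\lambda=\sum\lambda_j\epsilon_j$ be a weight of $U$. Using the Weyl group, we see that $\lambda_j$ and $-\lambda_j$ are both eigenvalues of $\mu_1$ on $U$. Therefore $|\lambda_j|\leq\frac12$ for all $j$. The coordinates of a weight lie either all in $\Z$ or all in $\frac12+\Z$, and the assertion follows.
\end{proof}

\section{Divisibility of traces}

Here we prove the divisibility theorem on which the rest of the paper depends. We write $\Zbar\subset\C$ for the ring of algebraic integers.

We start with linear algebra. Let $V_1,\ldots,V_s$ be free $\Z$-modules of finite rank. Suppose that each complexification has a grading $V_{b,\C}=\bigoplus_{\lambda\in P}V_{b,\lambda}$ by a free abelian group $P$ of finite rank. No compatibility between the gradings and the lattices is assumed. Put
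\begin{equation}\label{eq M}
M=\Lambda^{k_1}V_1\otimes\cdots\otimes\Lambda^{k_s}V_s .
\end{equation}
Then $M_\C$ is the direct sum of the \textit{blocks}
\[
M_\kappa=\bigotimes_{b,\lambda}\Lambda^{\kappa(b,\lambda)}V_{b,\lambda},
\]
where $\kappa$ runs over the families of nonnegative integers with $\sum_\lambda\kappa(b,\lambda)=k_b$ for all $b$. The \textit{weight} of $\kappa$ is $\sum_{b,\lambda}\kappa(b,\lambda)\lambda\in P$. The sum of the blocks of a given weight is a \textit{weight space} of $M_\C$. Let $\pi_\kappa$ be the projector onto $M_\kappa$.

\begin{lem}\label{lem integral}
Let $u\in\End_\Z(M)$ be an endomorphism whose complexification preserves every weight space. Then any product of copies of $u$ and of the projectors $\pi_\kappa$ has trace in $\Zbar$.
\end{lem}

\begin{proof}
We pass to leading terms, as in a Gr\"obner degeneration. The ring $\Zbar$ is the intersection of the valuation rings of $\C$. So it is enough to fix such a valuation ring $O$ and to find a basis of $M_\C$ in which $u$ and all the $\pi_\kappa$ have entries in $O$.

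Give $P$ a total order compatible with addition. Filter $V_b\otimes O$ by its intersections with the subspaces $\bigoplus_{\lambda'\leq\lambda}V_{b,\lambda'}$. A finitely generated torsion free $O$-module is free, so each step of this filtration is a direct summand and the successive quotients are free. Hence $V_b\otimes O$ has an $O$-basis of the form
\[
x_{b,j}=y_{b,j}+(\text{terms of smaller weight}),
\]
where the $y_{b,j}$ are homogeneous and form a basis of $V_{b,\C}$. Taking exterior and tensor products, we get an $O$-basis $(x_I)$ of $M\otimes O$ and a basis $(y_I)$ of $M_\C$. Each $y_I$ lies in a block, say of weight $\lambda_I$, and $x_I-y_I$ is a sum of terms of weight smaller than $\lambda_I$. In particular, the $x_J$ with $\lambda_J\leq\lambda$ form a basis of the sum of the weight spaces of weight at most $\lambda$.

The endomorphism $u$ preserves this sum and it preserves $M\otimes O$. Therefore
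\[
u(x_I)=\sum_{\lambda_J\leq\lambda_I}c_{JI}\,x_J,\qquad c_{JI}\in O.
\]
Comparing the components of weight $\lambda_I$ gives
\[
u(y_I)=\sum_{\lambda_J=\lambda_I}c_{JI}\,y_J .
\]
So $u$ has entries in $O$ with respect to $(y_I)$. In the same basis each $\pi_\kappa$ is diagonal with entries $0$ and $1$.
\end{proof}

\begin{thm}\label{thm divisibility}
Let $H$ be a Hodge lattice of $K3$ type and orthogonal rank $n\geq5$. Let
\[
H\overset{i}{\longrightarrow}M\overset{p}{\longrightarrow}H
\]
be morphisms of Hodge lattices, and let $a\in\C$ be the eigenvalue of $p\circ i$ on $H^{2,0}$.
\begin{enumerate}[(i)]
\item If $M$ is a direct sum of Tate twists of tensor products of Hodge lattices of weight one, then $a\in2^{e(n)}\,\Zbar$.
\item If $M$ is a direct sum of Tate twists of tensor products of exterior powers of Hodge lattices of weight one, then $a\in2^{e(n)-1}\,\Zbar$.
\end{enumerate}
\end{thm}

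Case (i) applies to the cohomology of products of curves. Case (ii) applies to the cohomology of products of curves and abelian varieties.

\begin{proof}
The number $a$ is additive over the direct summands of $M$. So we may assume that, up to a Tate twist, $M$ has the form \eqref{eq M} with each $V_b$ of weight one. In case (i) all $k_b$ are equal to $1$.

We use the Lie algebra $\fg_\sigma$ attached to $H$ and $V=\bigoplus V_b$, and we grade each $V_{b,\C}$ by the weights of $\fg_\sigma$. The maps $i$ and $p$ commute with $\fg_\sigma$. Hence Lemma \ref{lem integral} applies to $u=i\circ p$, and
\[
t(\kappa):=\tr(u\,\pi_\kappa)\in\Zbar
\]
for every $\kappa$. The traces of $i\circ p$ and $p\circ i$ on the respective $\epsilon_1$-weight spaces agree. By \eqref{eq weight space} we obtain
\begin{equation}\label{eq sum}
a=\sum_{\kappa\text{ of weight }\epsilon_1}t(\kappa).
\end{equation}

An element $w$ of the Weyl group lifts to the simply connected group with Lie algebra $\fg_\sigma$. The lift commutes with $u$ and carries $V_{b,\lambda}$ onto $V_{b,w\lambda}$. It therefore conjugates $\pi_\kappa$ into $\pi_{w\kappa}$, where $(w\kappa)(b,\lambda)=\kappa(b,w^{-1}\lambda)$. It follows that
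\begin{equation}\label{eq weyl}
t(w\kappa)=t(\kappa).
\end{equation}

Let $\Sigma$ be the subgroup of the Weyl group formed by the sign changes of $\epsilon_2,\ldots,\epsilon_r$, with an even number of changes if $n$ is even. Its order is $2^{r-1}$ for $n=2r+1$ and $2^{r-2}$ for $n=2r$. In both cases $|\Sigma|=2^{e(n)}$. The group $\Sigma$ fixes $\epsilon_1$, so it permutes the terms of \eqref{eq sum}. It acts freely on the set of spin weights and preserves their first coordinates.

Let $M_\kappa$ be a nonzero block of weight $\epsilon_1$, and let $\Sigma_\kappa\subset\Sigma$ be the stabilizer of $\kappa$. By Lemma \ref{lem spin}, only $0$ and spin weights occur in $\kappa$.

In case (i), $\kappa$ amounts to a choice of one weight of each $V_{b,\C}$, and $\Sigma_\kappa$ fixes each of these weights. Their sum is $\epsilon_1$, so one of them is a spin weight. Hence $\Sigma_\kappa$ is trivial.

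In case (ii), we compare the coefficients of $\epsilon_1$ and get
\[
\sum_{\lambda\text{ a spin weight}}2\lambda_1\sum_b\kappa(b,\lambda)=2 .
\]
The term indexed by $\lambda$ is an integer that is constant along the $\Sigma_\kappa$-orbit of $\lambda$, and each of these orbits has $|\Sigma_\kappa|$ elements. Hence $|\Sigma_\kappa|$ divides $2$.

The size of the $\Sigma$-orbit of $\kappa$ is thus $2^{e(n)}$ in case (i), and a multiple of $2^{e(n)-1}$ in case (ii). We conclude by \eqref{eq sum} and \eqref{eq weyl}.
\end{proof}

\section{Chow motives and birational motives}

We now translate Theorem \ref{thm divisibility} into the language of motives. A Chow motive of abelian type is a direct summand of a finite sum of Tate twists of motives $\mathfrak{h}(Y)$, where each $Y$ is a product of curves and abelian varieties.

\begin{cor}\label{cor chow}
Let $X$ be a smooth projective variety such that, for some $j$, the lattice $H=\HH^{2j+2}(X,\Z)(j)$ is of $K3$ type and has orthogonal rank $n\geq7$. Then the Chow motive of $X$ is not of abelian type, either with $\Z$-coefficients or with $\F_2$-coefficients. This applies to a very general polarized $K3$ surface and to a very general cubic fourfold.
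\end{cor}

\begin{proof}
It suffices to treat $\F_2$-coefficients. Suppose that $\Delta_X$ factors modulo $2$ through a sum of twists of motives $\mathfrak{h}(Y)$ as above. Lift both correspondences to integral ones. Their composition is $\Delta_X+2\Gamma$ for an integral correspondence $\Gamma$, so its eigenvalue on $H^{2,0}$ lies in $1+2\Zbar$. Since $e(n)\geq2$, this contradicts (ii) of Theorem \ref{thm divisibility}.
\end{proof}

Only the action on $H^{2,0}$ enters Theorem \ref{thm divisibility}, so there is also a statement for the birational motives of Kahn and Sujatha \cite{kahn}. A birational correspondence from $X$ to $Y$ is an element $\gamma\in\CH_0(Y_{\C(X)})$. The closure of $\gamma$ in $X\times Y$ induces a morphism of Hodge lattices $\HH^2(Y,\Z)\to\HH^2(X,\Z)$. Its restriction to $\HH^{2,0}(Y)$ depends only on $\gamma$ and is compatible with composition; see \cite{kahn} and \cite[\S\S 2--3]{shen}. The identity of $X$ is the class $\delta_X\in\CH_0(X_{\C(X)})$ of the generic point. Theorem \ref{thm divisibility} therefore gives the following.

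\begin{cor}\label{cor birational}
Let $X$ be a smooth projective variety such that $\HH^2(X,\Z)$ is of $K3$ type and has orthogonal rank $n\geq5$. If $m\,\delta_X$ is a sum of integral birational correspondences that factor through products of curves and abelian varieties, then $2^{e(n)-1}$ divides $m$. If only products of curves occur, then $2^{e(n)}$ divides $m$.\hfill$\square$
\end{cor}

\section{Domination by products of curves}

A dominant map, together with a multisection, gives a factorization of a multiple of the identity. This leads to restrictions on degrees.

\begin{thm}\label{thm degree}
Let $X$ be a smooth projective variety such that $\HH^2(X,\Z)$ is of $K3$ type and has orthogonal rank $n\geq5$. Let $Y$ be a product of smooth projective curves and let $f:Y\dashrightarrow X$ be a dominant rational map. Then every closed point of the generic fiber of $f$ has degree divisible by $2^{e(n)}$. In particular, if $\dim Y=\dim X$, then $2^{e(n)}$ divides $\deg f$.
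\end{thm}

\begin{proof}
The generic fiber is taken inside the domain of definition of $f$. Let $W$ be a smooth projective model of the closure in $Y$ of a closed point of degree $D$. We choose $W$ so that both $g:W\to Y$ and $h=f\circ g:W\to X$ are morphisms. Then $h$ is generically finite of degree $D$.

Let $i:\HH^2(X,\Z)\to\HH^2(Y,\Z)$ be induced by the closure of the graph of $f$, and let $p=h_*g^*$. For a holomorphic $2$-form $\omega$ on $X$, the class $i(\omega)$ is that of the form $f^*\omega$. Hence
\[
p(i(\omega))=h_*g^*f^*\omega=h_*h^*\omega=D\,\omega .
\]
By the K\"unneth formula, (i) of Theorem \ref{thm divisibility} applies. So $D/2^{e(n)}$ is a rational number and an algebraic integer.
\end{proof}

\begin{cor}\label{cor table}
Let $f$ be a generically finite dominant rational map from a product of curves to a variety $X$. Then $\deg f$ is divisible by
\begin{enumerate}[(i)]
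\item $512$, if $X$ is a very general polarized $K3$ surface;
\item $512$, if $X$ is a very general polarized hyperk\"ahler variety of $K3^{[k]}$-type, for example the variety of lines on a very general cubic fourfold;
\item $256$, if $X$ is any $K3$ surface of Picard number $3$;
\item $8$, if $X$ is a very general Enriques surface.
\end{enumerate}
\end{cor}

\begin{proof}
Statements (i) and (ii) follow from Remark \ref{rmk generic}. In (iii) the dimension of $T$ is the prime number $19$. So $E$ is totally real, and $E=\Q$ because $\dim T_\sigma\geq2$. We have $e(19)=8$.

In (iv), the $K3$ cover $\tilde X$ has $\dim T=12$, and $E=\Q$ by the argument of Remark \ref{rmk generic}. Write the source of $f$ as $C_1\times C_2$. By the birational invariance of the fundamental group, $\tilde X\to X$ pulls back to a class in $\HH^1(C_1,\Z/2)\oplus\HH^1(C_2,\Z/2)$. This class vanishes on a product $C_1'\times C_2'$ of \'etale covers whose total degree $d$ divides $4$. We get a rational map $C_1'\times C_2'\dashrightarrow\tilde X$ of degree $\frac d2\deg f$, and this number is divisible by $2^{e(12)}=16$.
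\end{proof}

\begin{rmk}
Theorem \ref{thm degree} is optimal for $n=5$. If $C$ is a very general curve of genus $2$, then $\HH^2(\mathrm{Jac}(C),\Z)$ has orthogonal rank $5$, and the sum map $C\times C\to\mathrm{Jac}(C)$ has degree $2=2^{e(5)}$.
\end{rmk}

\section{The case of Picard number one}

For $K3$ surfaces of Picard number one, odd degrees can be excluded without a genericity assumption. Real multiplication by a field of degree $7$ is not covered by Theorem \ref{thm degree} and needs its own argument.

\begin{thm}\label{thm picard one}
Let $S$ be a projective $K3$ surface of Picard number one. Then every dominant rational map $C_1\times C_2\dashrightarrow S$ has even degree.
\end{thm}

\begin{proof}
Let $H=\HH^2(S,\Z)$. Since $\dim T=21$ is odd, $E$ is totally real, and the orthogonal rank is $21$, $7$ or $3$. The first two cases follow from Theorem \ref{thm degree}. Assume that the orthogonal rank is $3$ and that the degree $D$ of the map is odd.

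Put $V_b=\HH^1(C_b,\Z)$ and $M=V_1\otimes V_2$. Take the K\"unneth components $i:H\to M$ and $p:M\to H$ of the morphisms in the proof of Theorem \ref{thm degree}. Then $p\circ i$ acts by $D$ on $H^{2,0}$, and hence on $T$. Let $u=i\circ p$.

We work with $\fg=\bigoplus_\tau\fg_\tau\cong\mathfrak{sl}_2^{\oplus7}$. The seven spaces $T_\tau$ and the line $N_\C$ are pairwise nonisomorphic irreducible representations of $\fg$. Fix a Cartan subalgebra of $\fg$, and let $0,\pm\epsilon_\tau$ be the weights of $T_\tau$. By Lemma \ref{lem spin}, the irreducible $\fg_\sigma$-summands of $V_{b,\C}$ have dimension at most $2$. The same holds for every $\fg_\tau$, because $\mathrm{Aut}(\C)$ acts semilinearly on $V_{b,\C}$ and on $\fm$, and permutes the ideals $\fg_\tau$ transitively. So the weights of $V_{b,\C}$ have the form $\sum\lambda_\tau\epsilon_\tau$ with $\lambda_\tau\in\{0,\pm\frac12\}$, and $V_{b,\epsilon_\tau/2}\oplus V_{b,-\epsilon_\tau/2}$ is an isotypic component for $\fg$.

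Write $\pi(\lambda,\lambda')$ for the projector onto the block $V_{1,\lambda}\otimes V_{2,\lambda'}$. The sum $\Pi_\tau$ of the four projectors $\pi(\pm\epsilon_\tau/2,\pm\epsilon_\tau/2)$ commutes with $\fg$. By Schur's lemma, $p\,\Pi_\tau\,i$ acts on $T_\tau$ by a scalar $a_\tau$ and on $N_\C$ by a scalar $c_\tau$. It is zero on $T_{\tau'}$ for $\tau'\neq\tau$, since $\fg_{\tau'}$ acts trivially on the image of $\Pi_\tau$.

The trace of $u$ on the $\epsilon_\tau$-weight space is $D$. The reflections in the $\epsilon_{\tau'}$ with $\tau'\neq\tau$ generate a $2$-group. This group permutes the blocks of weight $\epsilon_\tau$, and the only index that it fixes is $(\epsilon_\tau/2,\epsilon_\tau/2)$. That block contributes $a_\tau$ to the trace. By Lemma \ref{lem integral} and the invariance \eqref{eq weyl},
\begin{equation}\label{eq odd}
a_\tau\equiv D\equiv1\pmod{2\Zbar}.
\end{equation}

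Next let $\pi^+=\pi(\epsilon_\tau/2,-\epsilon_\tau/2)$ and $\pi^-=\pi(-\epsilon_\tau/2,\epsilon_\tau/2)$. Their sum is the part of $\Pi_\tau$ in weight zero. A lift of the reflection in $\epsilon_\tau$ exchanges $\pi^+$ and $\pi^-$, and it commutes with $u$ and with every $\Pi_{\tau'}$. We compute traces on the zero weight space of $H_\C$ and find, for $\tau'\neq\tau$,
\begin{align*}
a_\tau+c_\tau&=\tr\big(u\,(\pi^++\pi^-)\big)=2\tr(u\,\pi^+),\\
c_\tau c_{\tau'}&=\tr\big(u\,\Pi_{\tau'}\,u\,(\pi^++\pi^-)\big)=2\tr(u\,\Pi_{\tau'}\,u\,\pi^+).
\end{align*}
Both numbers lie in $2\Zbar$ by Lemma \ref{lem integral}. The first relation and \eqref{eq odd} give $c_\tau\equiv1\pmod{2\Zbar}$ for all $\tau$, which contradicts the second relation.
\end{proof}

\section{The exact multiple for $K3$ surfaces and cubic fourfolds}

We finish by showing that the bound of Theorem \ref{thm divisibility} is attained. The factorization is that of Kuga and Satake, carried out on a half-spin lattice in place of the whole Clifford algebra.

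Let $H$ be a Hodge lattice of $K3$ type and rank $2r\geq4$. Let $q:H\to\Z$ be a nondegenerate quadratic form. We assume that its bilinear form
\[
\langle v,w\rangle=q(v+w)-q(v)-q(w)
\]
is a morphism $H\otimes H\to\Z(-2)$ which polarizes $T$ up to sign. Let $G=\mathrm{Spin}(H_\Q,q)$ act on the even Clifford algebra $V=C^+(H,q)$ by left multiplication.

We use the Kuga--Satake construction in the following form; see \cite{ks}, \cite{deligne} and \cite[Chapter 4, \S 2]{huybrechts}. The action of the unit circle that defines the Hodge structure of $H$ lifts to $G(\R)$, and this lift makes $V$ a Hodge lattice of weight one. It is polarizable because $V_\Q$ is a sum of copies of $C^+(T)$. In particular, $G$-equivariant homomorphisms between $H$ and $V\otimes V$ or $\Lambda^2V$ are morphisms of Hodge lattices.

\begin{prop}\label{prop local}
Let $\ell$ be a prime that does not divide the determinant of $\langle\ ,\ \rangle$.
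\begin{enumerate}[(i)]
\item For some integer $c$ prime to $\ell$, the endomorphism $2^{r-2}c\cdot\id_H$ factors through a sum of copies of $V\otimes V$.
\item If $r\equiv3\pmod4$, then for some integer $c$ prime to $\ell$, the endomorphism $2^{r-3}c\cdot\id_H$ factors through a sum of copies of $\Lambda^2V$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be $V\otimes V$ or $\Lambda^2V$. Let $\mathfrak a\subset\End_\Z(H)$ be the subgroup generated by the compositions of $G$-equivariant homomorphisms $H\to M\to H$. Equivariance is a linear condition, so the formation of $\mathfrak a$ commutes with flat base change. Let $R$ be the unramified quadratic extension of $\Z_\ell$. It is faithfully flat over $\Z_{(\ell)}$. It is therefore enough to show that $\mathfrak a\otimes R$ contains $2^{r-2}\id$ in case (i) and $2^{r-3}\id$ in case (ii).

Over $R$ the form $q$ is hyperbolic, so that $H_R=F\oplus F^\vee$ with $F$ free of rank $r$. The Clifford algebra acts on $\bS=\Lambda^*F=\bS^+\oplus\bS^-$ by exterior products and contractions, and
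\[
V_R=\End(\bS^+)\times\End(\bS^-).
\]
Thus $\bS^+$ and $\bS^-$ are equivariant direct summands of $V_R$, each of rank $2^{r-1}$. Let $s\mapsto\bar s$ be the anti-automorphism of $\Lambda^*F$ that is the identity on $F$, and let $\beta(s,s')$ be the component of $\bar s\wedge s'$ in $\Lambda^rF\cong R$. This is Chevalley's pairing \cite[Chapter III]{chevalley}. It is perfect and $G$-invariant, and for $v\in H_R$ it satisfies
\begin{equation}\label{eq beta}
\beta(vs,s')=\beta(s,vs'),\qquad \beta(s',s)=(-1)^{r(r-1)/2}\beta(s,s').
\end{equation}
The pairing identifies the dual of $\bS^-$ with $\bS^+$ if $r$ is odd, and with $\bS^-$ if $r$ is even. So $\Hom(\bS^-,\bS^+)$ is an equivariant direct summand of $V_R\otimes V_R$.

Define $i:H_R\to\Hom(\bS^-,\bS^+)$ by Clifford multiplication. Since $\langle\ ,\ \rangle$ is perfect over $R$, we can define $p:\Hom(\bS^-,\bS^+)\to H_R$ by
\[
\langle p(\varphi),w\rangle=\tr(\varphi\circ w\,|\,\bS^+),\qquad w\in H_R .
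\]
Both maps are equivariant. In the Clifford algebra we have $vw+wv=\langle v,w\rangle$. The element $vw-wv$ lies in the semisimple Lie algebra of $G$, so it has trace zero on $\bS^+$. Hence
\[
\langle p(i(v)),w\rangle=\tr(vw\,|\,\bS^+)=2^{r-2}\langle v,w\rangle .
\]
This says that $p\circ i=2^{r-2}\id$, which proves (i).

Assume now that $r\equiv3\pmod4$. We identify $\bS^+\otimes\bS^+$ with $\Hom(\bS^-,\bS^+)$ by letting $s\otimes s'$ act as $t\mapsto\beta(t,s')s$. Then
\[
\langle p(s\otimes s'),w\rangle=\beta(ws,s'),
\]
which is alternating in $s$ and $s'$ by \eqref{eq beta}. So $p$ induces a map $p':\Lambda^2\bS^+\to H_R$. The tensor $i(v)$, viewed as a bilinear form on $\bS^-$, is $(t',t)\mapsto\beta(t',vt)$, and this is alternating as well. So $i$ is the composition of an equivariant map $i':H_R\to\Lambda^2\bS^+$ with $s\wedge s'\mapsto s\otimes s'-s'\otimes s$. We get $p\circ i=2\,p'\circ i'$, and hence $p'\circ i'=2^{r-3}\id$.
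\end{proof}

\begin{thm}\label{thm exact}
Let $H=\HH^2(S,\Z)$ for a projective $K3$ surface $S$, or $H=\HH^4(X,\Z)(1)$ for a smooth cubic fourfold $X$.
\begin{enumerate}[(i)]
\item There is an abelian variety $A$ such that $256\cdot\id_H$ factors through $\HH^2(A,\Z)$ as a morphism of Hodge lattices.
\item Assume that $S$ is a very general polarized $K3$ surface of any given degree, or that $X$ is very general. Then $m\cdot\id_H$ factors through a finite direct sum of Tate twists of integral cohomology groups of abelian varieties if and only if $256$ divides $m$.
\end{enumerate}
\end{thm}

\begin{proof}
The lattice $\HH^2(A,\Z)\oplus\HH^2(A',\Z)$ is a direct summand of $\HH^2(A\times A',\Z)$. Hence the integers $m$ for which $m\cdot\id_H$ factors through the second cohomology of some abelian variety form an ideal $I\subset\Z$. For (i) we need $256\in I\otimes\Z_{(\ell)}$ for every prime $\ell$. Both parts of Proposition \ref{prop local} can be used, since $V\otimes V$ is a direct summand of $\Lambda^2(V\oplus V)$.

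For a $K3$ surface, $H$ is even and unimodular of rank $22$. We take $q(v)=\frac12\,v\cdot v$ and apply (ii) of Proposition \ref{prop local} with $r=11$ at every prime. This gives $2^8\in I$.

For a cubic fourfold, $H$ is unimodular of rank $23$. The square $h^2$ of the hyperplane class has self-intersection $3$, and its orthogonal complement $H_0$ is even of rank $22$ and determinant $\pm3$; see \cite[Proposition 2.1.2]{hassett}. If $\ell$ is odd, we apply (i) of Proposition \ref{prop local} to $H\oplus\Z(-1)$ with $q(v,y)=v\cdot v+y^2$, and we get $1\in I\otimes\Z_{(\ell)}$. If $\ell=2$, we note that $3\cdot\id_H$ factors through $H_0\oplus\Z h^2$. The second summand is isomorphic to the second cohomology of an elliptic curve. To the first we apply (ii) of Proposition \ref{prop local} with $q(v)=\frac12\,v\cdot v$ and $r=11$. This gives $256\in I\otimes\Z_{(2)}$, and (i) is proved.

In (ii), sufficiency follows from (i). Necessity follows from (ii) of Theorem \ref{thm divisibility}, because the orthogonal rank is $21$ or $22$ by Remark \ref{rmk generic}, so that $e(n)-1=8$.
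\end{proof}

\begin{rmk}\label{rmk limit}
By (i) of Proposition \ref{prop local}, $512$ times the identity of $\HH^2(S,\Z)$ factors through a sum of copies of $V\otimes V$ for every projective $K3$ surface $S$. So (i) of Theorem \ref{thm divisibility} is also optimal for $n=21$. Any improvement of (i) of Corollary \ref{cor table} must use more about the curves than the fact that their first cohomology groups are Hodge lattices of weight one.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{cg} X. Chen and F. Gounelas, \textit{Isotrivial smooth curves on surfaces}, preprint (2026), arXiv:2607.19256.

\bibitem{chevalley} C. Chevalley, \textit{The algebraic theory of spinors}, Columbia University Press, 1954.

\bibitem{deligne} P. Deligne, \textit{La conjecture de Weil pour les surfaces $K3$}, Invent. Math. \textbf{15} (1972), 206--226.

\bibitem{shimura} P. Deligne, \textit{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, Part 2 (1979), 247--289.

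\bibitem{hassett} B. Hassett, \textit{Special cubic fourfolds}, Compositio Math. \textbf{120} (2000), 1--23.

\bibitem{huybrechts} D. Huybrechts, \textit{Lectures on $K3$ surfaces}, Cambridge University Press, 2016.

\bibitem{kahn} B. Kahn and R. Sujatha, \textit{Birational motives, I: pure birational motives}, Ann. K-Theory \textbf{1} (2016), 379--440.

\bibitem{ks} M. Kuga and I. Satake, \textit{Abelian varieties attached to polarized $K_3$-surfaces}, Math. Ann. \textbf{169} (1967), 239--242.

\bibitem{openai} OpenAI, \textit{Algebraicity of Kuga--Satake correspondences for $K3$ surfaces}, preprint (2026), github.com/openai/math.

\bibitem{paranjape} K. Paranjape, \textit{Abelian varieties associated to certain $K3$ surfaces}, Compositio Math. \textbf{68} (1988), 11--22.

\bibitem{satake} I. Satake, \textit{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. \textbf{87} (1965), 425--461.

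\bibitem{schoen} C. Schoen, \textit{Varieties dominated by product varieties}, Internat. J. Math. \textbf{7} (1996), 541--571.

\bibitem{shen} M. Shen, \textit{Birational Chow--K\"unneth decompositions}, arXiv preprint (2016).

\bibitem{zarhin} Yu. G. Zarhin, \textit{Hodge groups of $K3$ surfaces}, J. Reine Angew. Math. \textbf{341} (1983), 193--220.

\end{thebibliography}

\end{document}
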